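# Genus one curves and 0-cycles of odd degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraic extension of $\mathbb Q$ all of whose completions are algebraically closed. Assuming the finiteness of Tate–Shafarevich groups, we show that a smooth, projective, geometrically integral variety over $k$ has a 0-cycle of odd degree if and only if its Albanese torsor has odd order. There is no hypothesis on the geometry of the variety. The main step is unconditional: the same conclusion holds over any field of characteristic zero over whose finite extensions all genus one curves $y^2=g(x)$ have points. In both settings we prove that the unramified $H^3$ of a simply connected surface vanishes modulo 2.

## 1. Introduction

This paper is motivated by the gap between the theory of obstructions for 0-cycles and our ability to construct 0-cycles. Descent sets for 0-cycles were introduced in [BB], and Balestrieri [Bal] proved that descent under connected linear groups cuts out exactly the Brauer–Manin set. One would like these sets to detect global cycles. In degree one, Conjecture (E) of Colliot-Thélène, Sansuc, Kato and Saito (see [Wit]) gives the following prediction.

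**Conjecture 1.1.** *A smooth, projective, geometrically integral variety over a number field has a 0-cycle of degree 1 as soon as it has an adelic 0-cycle of degree 1 orthogonal to its Brauer group.*

Already for curves, the known proof [Sai] needs the standard hypothesis

> **(Sha)** Tate–Shafarevich groups of abelian varieties over number fields are finite.

Beyond curves, the known cases rely on special geometry, such as a fibration into suitable rationally connected varieties [HW]. A recent result reaches some surfaces of general type.

**Theorem 1.2** ([CTSS]). *Assume* (Sha). *Let $f_1,f_2$ be polynomials of even degree at least 6 over a number field, with independent full symmetric Galois groups and suitable primes of nodal reduction. If a smooth projective model of $y^2=f_1(x_1)f_2(x_2)$ has points everywhere locally, then it has a 0-cycle of degree 1.*

In positive characteristic more is known. Tian and Xu [TX] treat separably rationally connected varieties over global function fields, and an older theorem applies to every variety once the constant field is algebraically closed.

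**Theorem 1.3** ([Sch]). *The Tate conjecture for divisors on surfaces over finite fields implies the integral $\ell$-adic Tate conjecture, $\ell\ne p$, for 1-cycles on all smooth projective varieties over $\overline{\mathbb F}_p$.*

Our main aim is to prove an arithmetic statement of the same generality, at the prime 2. Call an algebraic extension $k$ of $\mathbb Q$ *locally closed* if, at every place of $k$, the union of the completions of the number fields in $k$ is algebraically closed. Over such a field no local condition remains. We write $\mathrm{Alb}^1_X$ for the Albanese torsor of $X$, and $H_1(X)$ for the first integral homology group of a complex model of $X$.

**Theorem 1.4** (Theorem 4.1). *Assume* (Sha). *Let $k$ be locally closed and let $X$ be a smooth, projective, geometrically integral variety over $k$.*

*(a) $X$ has a 0-cycle of odd degree if and only if the class of $\mathrm{Alb}^1_X$ has odd order.*

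*(b) If $H_1(X)=0$, then $\deg:\mathrm{CH}_0(X)/2^j\to\mathbb Z/2^j$ is bijective for all $j$.*

*(c) If $H_1(X)=0$ and $X$ is a surface, then $H^3_{\rm nr}(X,\mathbb Z/2)=0$.*

For example, let $X$ be a smooth complete intersection of dimension at least 3 over a number field. Its Brauer group is constant. Conjecture 1.1 therefore predicts that $X$ acquires a 0-cycle of degree 1 in *every* tower of number fields with locally closed union. Part (a) gives a 0-cycle of odd degree in every such tower, whatever the degrees of the equations. It does the same for all K3 and Enriques surfaces.

Locally closed fields have cohomological dimension at most 1, but this alone is not enough: there are quartic del Pezzo surfaces of index 2 over fields of cohomological dimension 1 [CTM]. Our second result, which is unconditional, shows that what is missing can be read off from genus one curves.

**Theorem 1.5** (Corollary 3.4). *Let $k$ be a field of characteristic zero. Suppose that, over every finite extension of $k$, every genus one curve $y^2=g(x)$ with $g$ a separable quartic has a rational point. Then (a), (b) and (c) hold for all smooth, projective, geometrically integral varieties over $k$.*

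We do not prove Conjecture 1.1 itself. Our arguments do not treat odd primes, nor fields over which local conditions survive.

The proof starts from an unramified class on a surface $X$ and represents it by a hermitian vector bundle. The Gram minors of this bundle define a complete intersection curve in the product of $X$ with a Tate curve. This expresses the class through Brauer classes on elliptic curves, which we then kill by quadratic twisting. Degenerating genus one curves are used in a different way, on rationally connected varieties, in [TX]. The simultaneous control of Selmer groups under twisting comes from [SSD], [MR] and [HS], and was applied to 0-cycles in [CTSS].

## 2. Preliminaries

All fields have characteristic zero, and $\Gamma_k$ is the absolute Galois group of $k$. Galois and unramified cohomology have coefficients in $\mathbb Z/2$, and $(f_1,\dots,f_i)$ is the cup product of the square classes of the $f_j$.

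**Definition 2.1.** A field $k$ is *special* if $\Gamma_k$ is a pro-2 group of cohomological dimension at most 1.

Finite extensions of a special field $k$ are special. We have $\mathrm{Br}\,k=0$, norm maps of finite extensions are surjective, and $k^*$ is 3-divisible. Moreover $k$ is large, that is, a smooth connected $k$-variety with a $k$-point has a dense set of them [CT].

Algebraic extensions of a locally closed field $k$ are locally closed, so they have trivial Brauer group by class field theory. The fixed field of a 2-Sylow subgroup of $\Gamma_k$ is therefore special.

### 2.1. Relative Picard varieties

**Lemma 2.2.** *Let $Y$ be a smooth, projective, connected complex variety of dimension at least 2. Let $\mathcal L$ be a tensor product of at least four very ample line bundles. Let $P$ parametrise tuples of $\dim Y-1$ sections of $\mathcal L$ cutting out a smooth curve $\Gamma$, together with a class in $\mathrm{Pic}^e\,\Gamma$ with prescribed image in $\mathrm{Alb}^e_Y$. Then $P$ is smooth and irreducible, and the fundamental group of a smooth projective model of $P$ is a quotient of $H_1(Y)_{\rm tors}$.*

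*Proof.* The discriminant in the affine space of tuples is irreducible, and its general point gives an irreducible curve with one node. Hence the open set $\mathcal H$ where $\Gamma$ is an integral curve has complement of codimension at least 2, and is simply connected. Each such $\Gamma$ generates $\mathrm{Alb}_Y$, so $P$ extends to a variety which is smooth and surjective over $\mathcal H$.

By the Lefschetz theorem, the general fibre is a connected abelian variety with fundamental group
$$\Lambda=\ker\big(H_1(\Gamma)\to H_1(Y)/{\rm tors}\big).$$
By [Nor, Lemma 1.5], the fundamental group of the total space is a quotient of $\Lambda$, hence of its monodromy coinvariants.

The vanishing cycles generate the kernel of $\Lambda\to H_1(Y)_{\rm tors}$ and are conjugate up to sign. A cuspidal member provides two of them with intersection number $\pm1$. By the Picard–Lefschetz formula, they all vanish in the coinvariants. ∎

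### 2.2. Presentations

Let $X$ be a smooth, projective, geometrically integral surface over a field $k$, with function field $F$. Let $T/k$ be a field extension and let $E$ be an elliptic curve over $T$ with origin $o$.

The Weil pairing identifies a class $\xi\in H^1(T,E[2])$ with a commutative extension
$$1\to\mathbb G_m\to\mathcal G_\xi\to E[2]\to1 .$$
The coboundary of the $E[2]$-torsor $[2]:E\to E$ is a class $b_\xi\in\mathrm{Br}(E)[2]$. It vanishes at $o$, and it has the same image as $\xi$ in $\mathrm{Br}\,E/\mathrm{Br}\,T=H^1(T,E)$. Thus $b_\xi=0$ exactly when the 2-covering defined by $\xi$ has a $T$-point.

For a very ample line bundle $H$ on $X$ and integers $n,d\ge8$, put
$$\mathcal M=H^{n}\boxtimes\mathcal O(d\cdot o),\qquad \mathcal L=\mathcal M^{2}\qquad\text{on }X_T\times E .$$

**Definition 2.3.** A *presentation* over $T$ is a tuple $w=(E,\xi,A,B)$, where $A,B\in H^0(\mathcal L)$ for some choice of $H,n,d$, such that

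- $\Sigma=\{A=0\}$ is a smooth surface and $\Gamma=\{A=B=0\}$ is a smooth curve;
- the pull-back of $b_\xi$ to $\Gamma$ is zero.

Its *class* is
$$c(w)=\mathrm{cores}_{T(\Sigma)/T(X)}\big(b_\xi\cup(B/s^2)\big)\in H^3(T(X)),$$
where $s$ is any nonzero rational section of $\mathcal M|_\Sigma$.

The only possible residue of $b_\xi\cup(B/s^2)$ on $\Sigma$ is $b_\xi|_\Gamma=0$. As $\Sigma\to X_T$ is proper, $c(w)$ lies in $H^3_{\rm nr}(X_T)$. The class commutes with extension of $T$, and it vanishes if $b_\xi=0$.

**Lemma 2.4.** *Let $U$ be a smooth geometrically integral curve over $k$, with smooth compactification $\overline U$. Let $w$ be a presentation over $k(U)$ which extends to a smooth family $(w_u)$ over $U$. For $g\in k(U)^*$ we have*
$$\sum_{u\in U}\mathrm{ord}_u(g)\,\mathrm{cores}_{k(u)/k}\,c(w_u)=\sum_{p\in\overline U\setminus U}\mathrm{cores}_{k(p)/k}\,\partial_p\big(c(w)\cup(g)\big).$$
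*The term at $p$ vanishes if $g(p)=1$. It also vanishes if $g$ is a unit at $p$, $\mathrm{cd}(k)\le1$, and $b_\xi$ dies over the geometric completion $\bar k((t))$ at $p$.*

*Proof.* Apply the reciprocity law on the curve $\overline U_F$ to $c(w)\cup(g)$. Closed points not coming from $\overline U$ contribute nothing, because $c(w)$ is unramified on $X_{k(U)}$. For $u\in U$, the family of surfaces $\Sigma$ is finite étale over the generic point of $X\times\{u\}$. So $c(w)$ is unramified there, with value $c(w_u)$. This gives the formula.

If $g$ is a unit at $p$, the residue at $p$ is $\partial_pc(w)\cup(g(p))$, which is zero if $g(p)=1$. In the last case, both factors die over $\bar k(X)$. Their product then lies in the second step of the Hochschild–Serre filtration for $\bar k/k(p)$, which is zero. ∎

### 2.3. Markings

We now parametrise the ways in which $b_\xi|_\Gamma$ can vanish. The map $\Gamma\to E$ has degree $\nu=4n^2H^2$. Let $\tilde\Gamma\to\Gamma$ be the pull-back of $[2]:E\to E$; it is geometrically connected by the Lefschetz theorem.

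A *descent* of a line bundle $\tilde{\mathcal N}$ on $\tilde\Gamma$ is a class in $\mathrm{Pic}\,\Gamma_{\bar T}$ which pulls back to $\tilde{\mathcal N}$. If descents exist, they form a torsor under $E[2]\subset \mathrm{Pic}^0\Gamma$.

The class $b_\xi|_\Gamma$ is the obstruction to lifting $\tilde\Gamma$ to a $\mathcal G_\xi$-torsor. A lift is a line bundle on $\tilde\Gamma$ whose group of automorphisms covering deck transformations is identified, as an extension, with $\mathcal G_\xi$. The geometric splittings of this extension are the descents. Hence
$$b_\xi|_\Gamma=0\iff\text{some line bundle on }\tilde\Gamma\text{ has a torsor of descents of class }\xi. \tag{2.1}$$

**Definition 2.5.** Fix a torsor $\mathfrak t$ representing $\xi$. A *marking* of degree $e>2g(\Gamma)$ consists of an effective divisor $\mathfrak m$ on $\tilde\Gamma$ and an isomorphism of the torsor of descents of $\mathcal O(\mathfrak m)$ with $\mathfrak t$, such that the descents $\mathcal N$ satisfy $\mathrm{Nm}_{\Gamma/E}\,\mathcal N\cong\mathcal O(e\cdot o)$.

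**Remark 2.6.** Since $\nu$ is even, all descents of a line bundle as in (2.1) have the same norm. Suppose that every point of $E(T)$ is the sum of the image of a 0-cycle of $\Gamma$. Twisting by such a 0-cycle and by fibres over $o$ then produces a marking.

For fixed $(E,\mathfrak t,H,n,d,e)$, marked presentations are the points of a variety $W$, and this construction works in families. Suppose that $H_1(X)=0$, and let $P$ be the variety of Lemma 2.2 for $Y=X\times E$. Then $W$ is a Severi–Brauer scheme over a dense open subset of the twist of $P$ by $\mathfrak t$.

Linearise $\mathcal L$ for the involution $-1$ of $E$ by viewing it as a pull-back from $X\times\mathbb P^1$. This gives an involution $\iota$ of $W$. Since $-1$ acts trivially on $E[2]$, the twist of $W$ by a quadratic character $\psi$ is the variety attached to $(E^\psi,\mathfrak t)$.

**Lemma 2.7.** *If $H_1(X)=0$, then $W$ is smooth and geometrically integral, and its smooth projective models have $H_1=0$. The fixed locus of $\iota$ has a geometrically integral connected component.*

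*Proof.* The first sentence follows from Lemma 2.2.

Take a general $\iota$-invariant pair $(A,B)$ over $\bar T$. The fixed points of $\iota$ on $\Gamma$ form four sets $R_t$, for $t\in E[2]$, each with $\nu$ elements. The restrictions of $(A,B)$ to the four surfaces $X\times\{t\}$ vary independently. By uniform position, the monodromy on these sets is $(S_\nu)^4$.

An invariant class $\mathcal N$ of degree $e$ has the form $\mathcal N_0\otimes\mathcal O(I)$, where $\mathcal N_0$ comes from $\Gamma/\iota$ and $I$ is a set of fixed points with $|I|\equiv e \bmod 2$. The set $I$ is determined up to complement, and the classes with given $I$ form a torsor under $\mathrm{Pic}^0(\Gamma/\iota)$. Consider those $I$ for which
$$|I\cap R_o|\le1,\qquad |I\cap R_t|=\nu/2\quad\text{for }t\ne o .$$
The norm condition holds because $\nu/2$ is even. The monodromy permutes these sets $I$ transitively. Tensoring with a nonzero element of $E[2]$ replaces $I\cap R_t$ by its complement in $R_t$ for two nonzero values of $t$, so it preserves this collection of sets.

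The set $I$ determines a linearisation of the pull-back of $\mathcal N$ to $\tilde\Gamma$. All fixed points of $\tilde\Gamma$ lie above $R_o$, so this is the linearisation which is trivial at the majority of them. In particular it does not depend on the choice of descent.

The divisors of invariant sections now sweep out an irreducible open subset of the fixed locus of $W_{\bar T}$. Its definition is invariant under Galois and under $E[2]$, so it is defined over $T$. The fixed locus is smooth, and the closure of this subset is the required component. ∎

## 3. Unramified classes split by a quadratic extension

In Lemma 3.1 and Theorem 3.2, $k$ is special, $K=k(\sqrt a)$ is a quadratic extension with conjugation $\sigma$, and $X$ is a smooth, projective, geometrically integral surface over $k$ with function field $F$. A nonzero section of an even power of a line bundle defines a square class in $F$.

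**Lemma 3.1.** *Let $\theta\in H^3_{\rm nr}(X)$ die over $K$. There are a very ample $H$, an integer $n\ge8$, an even $m\ge4$ and nonzero $G_i\in H^0(X,H^{2n})$, for $i\in\mathbb Z/m$, with the following properties.*

*(i) $G_i$ and $G_{i+1}$ have finitely many common zeros, and their residue fields contain $K$.*

*(ii) $h_i=G_{i+1}/G_{i-1}$ is nonconstant, and $(a,h_i)$ vanishes at each generic point of $\{G_i=0\}$.*

*(iii) $\theta=\sum_{i\in\mathbb Z/m}(a,G_i,G_{i+1})$.*

*(iv) For some $i$, the restriction of $h_i$ to $\{G_i=0\}$ has a simple zero at a smooth point of this curve.*

*Proof.* By [Ara], $\theta$ is a multiple of $(a)$. By Merkurjev's theorem, it is therefore the Arason invariant of $\langle1,-a\rangle\otimes q$ for some $q\in I^2F$. Let $h$ be the hermitian form for $FK/F$ induced by $q$, of even rank $r\ge2$. Its trace form is $\langle1,-a\rangle\otimes q$.

At a point $x$ of codimension one, the second residue of the trace form lies in $I^2k(x)$ and has Clifford invariant $\partial_x\theta=0$. Since $\mathrm{cd}\,k(x)\le2$, we have $I^3k(x)=0$, so this residue vanishes. By Jacobson's theorem on trace forms, $h$ has a self-dual lattice at $x$; this is automatic if $K\subset k(x)$. These lattices define a reflexive sheaf on $X_K$, hence a vector bundle $\mathcal V$, on which $h$ is nondegenerate.

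Choose a very ample $H$ such that $\mathcal V\otimes H$ is globally generated, and take $r$ general sections. Let $\mu_i\in H^0(X,H^{2i})$ be the leading principal minors of their Gram matrix, with $\mu_0=1$. Sylvester's identity gives
$$\mu_{i-1}\mu_{i+1}\equiv-\rho_i\,\sigma(\rho_i)\pmod{\mu_i},\qquad 1\le i<r, \tag{3.1}$$
where $\rho_i$ is the minor with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$.

We claim that $\mu_i,\mu_{i+1}$ have finitely many common zeros, and that $\mu_i,\mu_{i+1},\rho_i,\sigma\rho_i$ have none. In the space of all $r\times r$ matrices, the first locus has codimension 2. The second has codimension at least 3. Indeed, where $\mu_{i-1}\ne0$ it asks for three entries of a Schur complement to vanish, and three consecutive leading minors vanish only in codimension 3.

At a geometric point of $X$, the Gram matrix is a product $uv$ of two matrices which vary independently with the sections. The product map is smooth where $u$ or $v$ is invertible. The remaining locus is irreducible of codimension 2, and $\mu_i\neq0$ at its general point for $i<r$. So both codimension bounds persist, and the claim follows by Bertini.

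If a common zero of $\mu_i,\mu_{i+1}$ had a residue field not containing $K$, then (3.1) would force $\rho_i=\sigma\rho_i=0$ there. So all these residue fields contain $K$.

Take $n>\max(r,7)$ and $m=r+2$. Put
$$G_i=\mu_i\,p_i\,\sigma(p_i)\quad(0\le i\le r),\qquad G_{r+1}=p_{r+1}\,\sigma(p_{r+1}),$$
where the $p_i$ are general sections of the appropriate powers of $H$ on $X_K$. The only zeros of $p_i\sigma(p_i)$ whose residue fields do not contain $K$ lie in the finite set $\{p_i=\sigma p_i=0\}$. This set avoids $\{G_{i\pm1}=0\}$, which proves (i).

The divisor of $\mu_r$ is the norm of the divisor of the determinant of the $r$ sections. Hence the components of $\{\mu_r=0\}$, like those of $\{p_i\sigma(p_i)=0\}$, have function fields containing $K$. On the other components, (ii) follows from (3.1), because $-1$ is a norm from $K$. Property (iv) holds for $i=r+1$ at a common zero of $p_{r+1}$ and $p_0$.

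Finally, $h\cong\langle\mu_0\mu_1,\dots,\mu_{r-1}\mu_r\rangle$, and $\mu_r$ is a norm since $q\in I^2F$. In the Witt ring we have $2\langle\!\langle a\rangle\!\rangle=0$ and $\langle\!\langle xy\rangle\!\rangle=\langle\!\langle x\rangle\!\rangle+\langle\!\langle y\rangle\!\rangle-\langle\!\langle x,y\rangle\!\rangle$. The trace form of $h$ is therefore $\sum_i\langle\!\langle a,\mu_{i-1},\mu_i\rangle\!\rangle$. Its Arason invariant gives (iii). ∎

**Theorem 3.2.** *If $\theta\in H^3_{\rm nr}(X)$ dies over $K$, then $\theta=\sum_j\mathrm{cores}_{k_j/k}\,c(w_j)$ for some marked presentations $w_j$ over finite extensions $k_j$ of $k$.*

*Proof.* Take the $G_i$ from Lemma 3.1. We first construct a presentation over $T=k((\pi))$.

*Step 1: the elliptic curve.* Let $E=\mathbb G_m/\pi^{2m\mathbb Z}$ be the Tate curve, with coordinate $u$. It has a projective model $\mathcal E$ over $k[[\pi]]$ whose special fibre is a polygon of lines $Z_i$, $i\in\mathbb Z/m$, with coordinates $s_i=u/\pi^{2i}$. The point $s_i=0$ is glued to $s_{i+1}=\infty$.

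Squaring defines a double cover $\mathbb G_m/\pi^{m\mathbb Z}\to E$, which corresponds to a point $t\in E[2](T)$. This cover extends to an étale cover of the smooth locus of $\mathcal E$, given on $Z_i$ by $\sqrt{s_i}$. Put $\xi=(a)\otimes t$. Then $b_\xi$ extends over the smooth locus of $\mathcal E$ and restricts to $(a,s_i)$ on $Z_i$.

*Step 2: the sections.* Define rational functions $A_0,B_0$ on the polygon, with coefficients in $H^0(X,H^{2n})$, by
$$A_0|_{Z_i}=G_i\quad(i\text{ even}),\qquad A_0|_{Z_i}=\frac{s_iG_{i-1}-G_{i+1}}{s_i-1}\quad(i\text{ odd}),$$
and by the same formulas for $B_0$ with the parities exchanged. The values agree at the nodes.

Choose effective divisors $D_A,D_B$ on $\mathcal E$ of the same degree $2d\ge16$, each with sum $o$ in $E(T)$. We take them to consist of sections of the smooth locus with pairwise distinct reductions. We also require $D_A$ to contain the points $u=\pi^{2i}$ for odd $i$, and $D_B$ those for even $i$.

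Then $A_0$ and $B_0$ are sections of $H^{2n}\boxtimes\mathcal O(D_A)$ and $H^{2n}\boxtimes\mathcal O(D_B)$ on the special fibre. They lift to $X\times\mathcal E$, because $\mathcal O(D_A)$ and $\mathcal O(D_B)$ have no $H^1$ on the polygon. On the generic fibre both line bundles are isomorphic to $\mathcal L$. By Bertini, we may choose lifts $A,B$ with $\Sigma$ and $\Gamma$ smooth. Write $\Gamma_0=\{A_0=B_0=0\}$.

*Step 3: $b_\xi$ vanishes on $\Gamma$.* The Brauer group of the function field of a curve over a complete discretely valued field injects into the product of the Brauer groups of its completions at all discrete valuations [CTPS, Theorem 4.3]. The units of $k[[\pi]]$ are 3-divisible, so such a valuation is either trivial or $\pi$-adic on $T$. In the first case, we may evaluate $b_\xi$ at the corresponding closed point of $\Gamma$.

It is therefore enough to show that $b_\xi$ vanishes at each point of $\Gamma$ with values in a complete discretely valued extension of $T$. Let $y\in\Gamma_0$ be the reduction of such a point, and $x$ its image in $X$.

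- If $y$ lies over a node of the polygon, then $G_i(x)=G_{i+1}(x)=0$ for some $i$. By (i), $a$ is a square in the complete field.
- If $y$ lies over a smooth closed point, the value of $b_\xi$ comes from the Brauer group of a finite extension of $k$, which is zero.
- If $y$ lies over the generic point of $Z_i$, then $G_i(x)=0$ and $s_iG_{i-1}(x)=G_{i+1}(x)$. If $x$ is closed, this forces $G_{i\pm1}(x)=0$, and (i) applies. Otherwise $b_\xi(y)=(a,h_i)(x)$, which is zero by (ii).

Thus $w=(E,\xi,A,B)$ is a presentation.

*Step 4: its class.* We compute $c(w)$ over $F((\pi^{1/2}))$, as a sum over the zeros of $A$ on $E$. Zeros which reduce to one of the additional points of $D_A$ contribute nothing, since $b_\xi$ vanishes there.

There is one further zero for each odd $i$. It is rational and reduces to the point $s_i=h_i$ of $Z_i$, so $b_\xi$ takes the value $(a,h_i)$ there. The square class of $B/s^2$ at this zero is $G_i\cdot g_i(h_i)$ for some $g_i\in k(s_i)^*$. The symbol $(a,s_i,g_i(s_i))$ is zero, because $\mathrm{cd}\,k(s_i)\le2$. By (iii),
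$$c(w)=\sum_{i\text{ odd}}(a,h_i,G_i)=\theta\qquad\text{in }H^3\big(F((\pi^{1/2}))\big). \tag{3.2}$$

*Step 5: a marking.* Let $T_\infty=\bigcup_j k((\pi^{1/j}))$. We check the hypothesis of Remark 2.6 over $T_\infty$. Fibres of $\Gamma\to E$ give all of $\nu E(T_\infty)$, and $E(T_\infty)/\nu=k^*/k^{*\nu}$.

Let $\varepsilon\in k^*$, let $\kappa$ be the residue field of the point in (iv), and write $\varepsilon=N_{\kappa/k}(\varepsilon')$. The cover $h_i=\varepsilon'z^\nu$ of $\{G_i=0\}$ has a smooth $\kappa$-point, hence infinitely many, as $\kappa$ is large. This gives a smooth $\kappa$-point of $\Gamma_0$ with $s_i\in\varepsilon'\kappa^{*\nu}$. By Hensel's lemma it lifts to $\Gamma$. The trace of its image in $E$ has class $\varepsilon$, as required.

After replacing $\pi$ by a root, we may thus assume that $w$ is marked and that (3.2) holds over $F((\pi))$.

*Step 6: conclusion.* Spread the marked presentation out over a smooth $k$-variety. Evaluation of an étale cohomology class is locally constant on points with values in the henselian field $F((\pi))$. So (3.2) survives a small $\pi$-adic perturbation.

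By Greenberg's approximation theorem, we may assume that $w$ is defined over the function field of a curve $U$, and that $k((\pi))$ is the completion at a rational point $p_0\in\overline U\setminus U$. Choose $g\in k(U)^*$ with a simple zero at $p_0$ and value 1 at the other points of $\overline U\setminus U$. The right-hand side of the formula in Lemma 2.4 is then $\theta$. ∎

**Proposition 3.3.** *Let $k$ be a field such that the fixed field $k'$ of a 2-Sylow subgroup of $\Gamma_k$ is special. Suppose that $c(w)=0$ for every marked presentation $w$ on a surface with $H_1=0$ over a finite extension of $k'$. Then (a), (b) and (c) of Theorem 1.4 hold over $k$.*

*Proof.* (c) By corestriction we may assume that $k=k'$. A class in $H^3_{\rm nr}(X)$ dies over $\bar k$, since $\mathrm{cd}\,\bar k(X)=2$. Hence it dies at the top of a finite tower of quadratic extensions of $k$. By Theorem 3.2 and the hypothesis, we can descend this tower one step at a time.

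(b) Suppose first that $X$ is a surface. By Bloch–Ogus theory, the kernel of $\mathrm{CH}_0(X)/2\to H^4_{\text{ét}}(X,\mathbb Z/2)$ is a quotient of $H^3_{\rm nr}(X)=0$. The target is $\mathbb Z/2$, because $\mathrm{cd}_2(k)\le1$ and $H^3_{\text{ét}}(X_{\bar k},\mathbb Z/2)=0$. So every 0-cycle of even degree is divisible by 2 in $\mathrm{CH}_0(X)$, and (b) follows.

In higher dimension, every 0-cycle lies on a smooth complete intersection surface in $X$, which again has $H_1=0$. In lower dimension, multiply $X$ by a projective space.

(a) Necessity is clear. For sufficiency we may assume that $k=k'$ and that $\dim X\ge2$; then $\mathrm{Alb}^1_X$ has a $k$-point. Let $P$ be the variety of Lemma 2.2 for $Y=X$, $e=1$ and this point.

A smooth compactification of $P$ has finite geometric fundamental group. Its universal cover descends to $k$, as $\Gamma_k$ is projective. By (b) this cover has a point of odd degree, that is, a $k$-point. Since $k$ is large, $P(k)\ne\emptyset$. This gives a curve in $X$ with a rational divisor class of degree 1, and the class is represented by a divisor because $\mathrm{Br}\,k=0$. ∎

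**Corollary 3.4.** *Theorem 1.5 holds.*

*Proof.* The curve $y^2=\alpha x^4+\beta$ maps to the conic $y^2=\alpha x^2+\beta$. So all quaternion algebras over finite extensions of $k$ split, and $k'$ is special. Over a special field, every 2-covering of an elliptic curve has the form $y^2=g(x)$. The hypothesis passes to algebraic extensions, so $b_\xi=0$ for every presentation over a finite extension of $k'$. Now apply Proposition 3.3. ∎

## 4. Quadratic twists and locally closed fields

In this section we assume (Sha) and prove our main result.

**Theorem 4.1.** *Let $k$ be locally closed and let $X$ be a smooth, projective, geometrically integral surface over $k$ with $H_1(X)=0$. Then $c(w)=0$ for every marked presentation $w$ over $k$. Consequently, Theorem 1.4 holds.*

The 2-covering attached to $w$ need not have a point. We will instead move $w$, along a curve in $W/\iota$, to presentations on a quadratic twist of $E$ where it does. This needs some preliminary results.

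Let $p:D\to D'$ be a double cover of smooth projective curves with $r>0$ branch points. Its Prym variety $J=\ker(\mathrm{Nm})$ is connected. By [Mum], the module $M=J[2]$ sits in an exact sequence
$$0\to M'\to M\to M''\to0. \tag{4.1}$$
Here $M'=\mathrm{Jac}(D')[2]$ is the kernel of the induced polarisation $\lambda:J\to J^\vee$, and $M''$ is the space of even sets of branch points modulo complement.

**Lemma 4.2.** *Let $V$ be a smooth, projective, geometrically integral variety over a number field $L$, with $H_1(V)=0$. Let $\iota$ be an involution whose fixed locus has a geometrically integral connected component, and let $w\in V(L)$. There are a ramified double cover $D\to D'$ of geometrically integral curves, an equivariant morphism $D\to V$, and an unramified point of $D(L)$ above $w$, with the following properties.*

*(1) We have $r\ge8$ and $4\mid r$. Both $M'$ and $M''$ carry Galois-invariant nondegenerate quadratic forms.*

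*(2) There is a finite set $Q=Q'\sqcup Q''$ of odd primes, avoiding any given finite set, at each of which inertia acts on $T_2J$ through the powers of a transvection. At $Q'$ it acts nontrivially on $M'$ and trivially on $M''$. At $Q''$ it acts trivially on $M'$ and by a transposition on $M''$.*

*Let $\Theta'$ and $\Theta''$ be the sets of elements of the inertia groups above $Q'$ and $Q''$ which act nontrivially on $M$. Let $\Pi'$ and $\Pi''$ be the closed normal subgroups of $\Gamma_L$ they generate, and put $\Pi=\Pi'\Pi''$. For $\tau\in\Theta'\cup\Theta''$, let $\delta_\tau$ generate $(\tau-1)M$.*

*(3) The $\delta_\tau$ with $\tau\in\Theta'$ span $M'$, and the graph joining $\tau$ to $\tau'$ when $\langle\delta_\tau,\delta_{\tau'}\rangle=1$ is connected. The same holds for $\Theta''$ and the images of the $\delta_\tau$ in $M''$.*

*(4) $\Pi$ and $\Gamma_L$ have the same image in $\mathrm{Aut}(M')\times\mathrm{Aut}(M'')$. The image in the second factor is $S_r$.*

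*(5) $M^{\Pi'}=0$.*

*Proof.* Multiply $V$ by $(\mathbb P^1)^3$, with $\iota$ acting by $z\mapsto-z$ on each factor. We may then assume that $w$ is not fixed and that all fixed components have codimension at least 3.

Blow up a geometrically integral fixed component and take the quotient by $\iota$. Cut the quotient by general hypersurfaces of large even degree through the image $w'$ of $w$, until we reach a surface $S'$. It misses the other fixed components, so it is smooth. Its double cover $S$ is branched along a smooth geometrically connected curve $\mathfrak B$. The quasi-projective Lefschetz theorem [GM] gives $H_1(S)=0$, and hence $H_1(S')=0$.

Blow up $w'$, with exceptional curve $\mathfrak e$. Consider the very ample class $N=K_{S'}+\mathcal O(2j)-\mathfrak e$ for large $j$. By adjunction, smooth members of $|N|$ have a rational theta characteristic, which gives the quadratic form on $M'$. The class of $\mathfrak B$ is twice a class restricted from the smooth locus of the quotient, and our hypersurfaces have even degree. So $4\mid r=N\cdot\mathfrak B$, and $I\mapsto|I|/2$ is a quadratic form on $M''$. We take $j$ so large that $r\ge8$ and the genus is at least 5.

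Take a general pencil in $|N|$. Each degenerate member has either one node away from $\mathfrak B$ or one simple tangency with $\mathfrak B$. In both cases the Prym variety is semistable of toric rank one. A node gives a Picard–Lefschetz transvection on $M'$, and a tangency gives a transposition on $M''$.

Since $H_1(S')=0$, the vanishing cycles of the nodes span $M'$. They form one orbit under the group $G'$ generated by their transvections, so their intersection graph is connected and $G'$ acts irreducibly. The transpositions generate $S_r$, because $\mathfrak B$ is connected.

By [McL], an irreducible subgroup of an orthogonal group of $\mathbb F_2^{2g}$ which is generated by transvections is the full orthogonal group, or is $S_{2g+1}$ or $S_{2g+2}$ in its standard representation. For $g\ge5$, each of these is its own normaliser in the orthogonal group. Hence the arithmetic and geometric monodromy groups of $M'\oplus M''$ both equal $G'\times S_r$.

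By Hilbert irreducibility with weak approximation [Eke], we can choose a member $D'$ of the pencil with two properties. First, Galois acts on $M$ through the full arithmetic monodromy group. Second, the parameter of $D'$ meets each degenerate closed point transversally modulo some large prime. These primes form $Q$, and inertia there acts through the corresponding local monodromy. The point $D'\cap\mathfrak e$ lifts to the required rational point. This proves (1)–(4).

Suppose that (5) fails. As $M'$ has no $\Pi'$-invariants and $M''$ is simple, $M^{\Pi'}$ splits (4.1). This splitting is equivariant for the geometric monodromy of the pencil, hence for that of all of $|N|$.

Restrict, over $\bar L$, to the members through two general points $p_1,p_2\in\mathfrak B$. The element $\{p_1,p_2\}\in M''$ lifts to an invariant element of $M$. This means that $\mathcal O(p_1+p_2)$ is a square on the generic such curve. Reducible members have codimension at least 2, so the Picard group of that curve is the Picard group of the surface blown up at $p_1$ and $p_2$. The sum of the two exceptional classes is not divisible by 2, which is a contradiction. ∎

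Let $\mathcal T\subset\mathrm{Pic}^1_D$ be the fibre of the norm map above $w'$. It is a $J$-torsor with a rational point. Its $\iota$-fixed points form an $M$-torsor, whose class $x$ lies in $\mathrm{Sel}_2(J)$. The image $x''\in H^1(L,M'')$ is the torsor of odd sets of branch points modulo complement, so $x''\ne0$.

**Lemma 4.3.** *Let $\mathsf M$ be $M'$ or $M''$, and let $\beta\in H^1(L,\mathsf M)$ be nonzero and unramified at $Q$. If $\mathsf M=M''$, assume that $\beta\ne x''$. There is $\gamma\in\Pi$ such that*

- *$\gamma$ has no nonzero fixed vector on the other one of the two modules;*
- *$\mathsf M/(\gamma-1)\mathsf M$ has order 2 and is generated by $\beta(\gamma)$;*
- *$x(\gamma)\in(\gamma-1)M$.*

*There is also $\gamma_0\in\Pi$ with no nonzero fixed vector on $M$.*

*Proof.* A product of symplectic transvections along a basis has no nonzero fixed vector. By (2) and (3), this gives $\gamma_0$. Normalise the cocycles $x$ and $\beta$ so that they vanish at $\gamma_0$.

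Let $\Theta$ be $\Theta'$ or $\Theta''$, according to $\mathsf M$. Both classes are unramified at $Q$; for $x$, see the first paragraph of the next proof. So for $\tau\in\Theta$ we can write $x(\tau)=x_\tau\delta_\tau$ and $\beta(\tau)=\beta_\tau\delta_\tau$. Call $(x_\tau,\beta_\tau)\in\mathbb F_2^2$ the *type* of $\tau$. A direct calculation shows that, if $\tau$ and $\tau'$ are adjacent, then conjugating $\tau$ by $\tau'$ adds both their vectors $\delta$ and their types.

We claim that type $(0,1)$ occurs. Suppose not. If $\beta_\tau=0$ for all $\tau$, then $\beta$ vanishes on the normal subgroup generated by $\Theta$. That subgroup has no invariants on $\mathsf M$, so $\beta=0$ by inflation–restriction. Hence type $(1,1)$ occurs.

If $x_\tau=\beta_\tau$ for all $\tau$, the same argument gives $\beta=x''$ when $\mathsf M=M''$. When $\mathsf M=M'$, it gives $\beta=x$ in $H^1(L,M)$ by (5), which contradicts $x''\ne0$. Hence type $(1,0)$ occurs too.

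Take a shortest path from an element of type $(1,1)$ to one of type $(1,0)$. Its interior vertices have type $(0,0)$. Conjugating its first vertex by its second either produces type $(0,1)$ or shortens the path. This proves the claim.

Let $\tau$ have type $(0,1)$, and put $\gamma=\tau\gamma_0$. On $\mathsf M$, the map $\gamma-1$ is a rank one perturbation of the invertible map $\gamma_0-1$. The Dickson invariant $\mathrm{rank}(g-1)\bmod2$ is a homomorphism on the orthogonal group, so $\gamma-1$ has corank exactly one. Its cokernel is generated by $\delta_\tau=\beta(\gamma)$, and $x(\gamma)=0$. On the other module, $\gamma$ acts as $\gamma_0$. ∎

**Proposition 4.4.** *Let $E$ be an elliptic curve over $L$ with root number $-1$ and $\mathrm{Gal}(L(E[2])/L)=S_3$, and let $0\ne\xi\in\mathrm{Sel}_2(E)$. Choose $D$ as in Lemma 4.2, with $E$ of good reduction at $Q$. There is a quadratic character $\psi$ of $\Gamma_L$ such that $\xi$ dies in $H^1(L,E^\psi)$ and $\mathcal T^\psi(L)\ne\emptyset$.*

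*Proof.* At a prime of $Q$, property (2) shows that the inertia coinvariants of $T_2J$ are torsion-free. The component group of $J$ therefore has odd order. So the Kummer image in $H^1(L_v,M)$ is the unramified subgroup, both for $J$ and for its unramified twist. The same is true for $E$.

The Kummer conditions for $J^\psi$ induce local conditions on $M'$ and $M''$. These are the Kummer conditions for $\lambda$ and for the isogeny $\lambda':J^\vee\to J$ with $\lambda'\lambda=2$. Both isogenies are symmetric, so both sets of conditions are self-dual. Write $\mathrm{Sel}^\psi(\mathsf M)$ for the Selmer group of $\mathsf M\in\{M',M'',E[2]\}$.

We start from $\psi=1$ and modify it one prime at a time. Let $S_0$ consist of the places above $2\infty$, the bad primes of $E$, the bad primes of $J$ outside $Q$, and the primes where $\psi$ ramifies. Let $L_0$ be generated by the square roots of the elements of $L^*$ with even valuation outside $S_0$. This finite extension is unramified at $Q$, so $\Pi$ acts trivially on it.

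Given $\gamma\in\Gamma_{L_0}$, use Chebotarev's theorem to choose a prime $v\notin S_0\cup Q$ whose Frobenius agrees with $\gamma$ on $L_0$, on our modules, and on the cocycles of all the Selmer classes considered. As $v$ splits in $L_0$, class field theory provides a quadratic character which is ramified exactly at $v$ and locally trivial on $S_0$. Multiply $\psi$ by this character.

Only the local conditions at $v$ change. For $E$ and for $J$, the new condition meets the unramified subgroup trivially ([MR, §2], [HS, §4]). We will always choose $\gamma$ without nonzero fixed vectors on at least one of $M'$ and $M''$. That module has no local cohomology at $v$, so its Selmer group is unchanged, and the transversality passes to the other module. Poitou–Tate duality then gives the following rule.

> If evaluation at $\gamma$ maps $\mathrm{Sel}^\psi(\mathsf M)$ onto $\mathsf M/(\gamma-1)\mathsf M$, then the new Selmer group is the kernel of this map.

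First use the elements $\gamma$ of Lemma 4.3. The classes $x$ and $\xi$ are locally trivial at each new prime, so they remain Selmer classes. After finitely many steps, $\mathrm{Sel}^\psi(M')=0$ and $\mathrm{Sel}^\psi(M'')=\langle x''\rangle$. Hence
$$\mathrm{Sel}_2(J^\psi)=\langle x\rangle. \tag{4.2}$$

We now treat $E$. Our characters are trivial at the infinite places and at the bad primes of $E$, so $E^\psi$ always has root number $-1$. Hypothesis (Sha) implies the parity conjecture for elliptic curves over number fields [DD]. So $E^\psi$ has odd rank, and $\mathcal S=\mathrm{Sel}^\psi(E[2])$ has odd dimension.

If $\dim\mathcal S\ge3$, choose a surjection $\phi:\mathcal S\to E[2]$ killing $\xi$. Since $E[2]$ is absolutely simple and $H^1(S_3,E[2])=0$, evaluation maps $\Gamma_{L(E[2])}$ onto $\mathrm{Hom}(\mathcal S,E[2])$. Taking a commutator with an element of order 3 on $E[2]$, we find $\gamma\in\Gamma_{L_0(E[2])}$ inducing $\phi$. By (4), we can multiply $\gamma$ by an element of $\Pi$ so that it acts as $\gamma_0$ on $M'\oplus M''$; this does not alter $\phi$. The resulting twist replaces $\mathcal S$ by $\ker\phi$ and preserves (4.2).

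We eventually reach $\mathcal S=\langle\xi\rangle$. The rank of $E^\psi$ is then 1, so $\xi$ dies in $H^1(L,E^\psi)$.

It remains to show that $\mathcal T^\psi$, whose class is the image of $x$, is trivial. Suppose not. By (4.2), $J^\psi$ has rank 0 and the 2-primary part of its Tate–Shafarevich group is cyclic. The genus of $D^\psi$ is odd because $4\mid r$, and $D^\psi$ has a divisor of degree 2. So $\mathrm{Pic}^{g-1}_{D^\psi}$ has a rational point, and the Cassels–Tate pairing of $\mathrm{Jac}(D^\psi)$ is alternating [PS].

The restriction of this pairing to our cyclic group is zero. By nondegeneracy, $\lambda[\mathcal T^\psi]=0$. Now $(J^\psi)^\vee(L)$ is finite of odd order, so the image of $x$ in $H^1(L,J^\vee[2])$ is zero. This image comes from $x''$ through the exact sequence
$$0\to M''\to J^\vee[2]\to M'\to0 .$$
As $M'$ has no Galois invariants, we get $x''=0$, a contradiction. ∎

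*Proof of Theorem 4.1.*

*Step 1: Selmer classes.* Let $w$ be a marked presentation over a number field $L$, with $(E,\xi)$ as in Proposition 4.4. We show that $c(w)$ dies over every locally closed field $k\supset L$.

By Lemma 2.7, we can apply Lemma 4.2 to a smooth equivariant compactification of $W$. The equivariant map from $D$ defines a family of presentations over an open subset $U\subset D'$ containing $w'$. Its elliptic curve is the twist of $E$ by $D\to D'$, and its fibre at $w'$ is $w$.

Let $\psi$ be given by Proposition 4.4. Since $\mathrm{Br}\,k=0$, a point of $\mathcal T^\psi$ is represented by a divisor on $D^\psi_k$, which we may take to lie above $U$. Its image in $D'_k$ is linearly equivalent to $w'$. At each point of this divisor, the elliptic curve of the presentation is $E^\psi$. There $b_\xi=0$, so the class of the presentation is zero.

The class $\xi$ dies over $\bar k$, so the boundary terms in Lemma 2.4 vanish. That lemma gives $c(w)=0$ over $k$.

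*Step 2: reduction to Step 1.* Let $w$ be any marked presentation over $k$. As $\mathrm{Br}\,k=0$, the 2-covering attached to $\xi$ has an equation $y^2=g_1$, with $g_1$ a binary quartic whose roots form $\mathfrak t$.

Choose a separable quartic $g_2$ such that the line through $g_1$ and $g_2$ in $\mathbb P^4$ misses the surface of squares and meets the discriminant transversally. Consider the family of curves
$$C_z:\quad y^2=z_0^2\,g_1+z_1^2\,g_2,\qquad z=(z_0:z_1)\in\mathbb P^1 .$$
The geometric monodromy on the four roots is $S_4$, and the $j$-invariant is nonconstant. Every member of the family over $\bar k((t))$ has a point, since the quartic has nonzero reduction for primitive $(z_0,z_1)$.

The varieties $W$ attached to the smooth members of this family form a smooth family with geometrically integral fibres. By Bertini, its total space contains a smooth geometrically integral curve $U$ through $w$ over which the monodromy is still $S_4$.

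Descend everything to a totally imaginary number field $k_0\subset k$. Outside a finite set $S_1$ of primes, the reduction of the line misses the squares and the residue field is large. By the Weil bounds and Hensel's lemma, every smooth member $C_z$ over a finite extension of $k_0$ is soluble at all places not above $S_1$. As $k$ is locally closed, we can enlarge $k_0$ inside $k$ so that $y^2=g_1$ is soluble at all places above $S_1$.

Take a large odd integer $l$. By [Eke], applied to the linear system $|l\cdot w|$ on $\overline U$, there is a closed point $u\in U$ in this system such that

- the quartic at $u$ has Galois group $S_4$ over $k_0(u)$;
- $u$ is close to the divisor $l\cdot w$ at all places above $S_1$;
- at one further prime, $u$ is close to a divisor containing a pole of $j$.

By the second condition, $\xi_u\in\mathrm{Sel}_2(E_u)$. By the third, $E_u$ has potentially multiplicative reduction at some prime $v$ of $k_0(u)$.

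If $E_u$ has root number $-1$, put $L=k_0(u)$. Otherwise, let $L/k_0(u)$ be a cubic extension with the following local behaviour. It is split at all infinite places and at all bad primes other than $v$. Above $v$ it has one place of local degree 1, and one of local degree 2 at which $E_u$ is split multiplicative. It is totally ramified at some good odd prime. Then the root number over $L$ is $-1$, and the Galois group of $E_u[2]$ is still $S_3$.

By Step 1, or trivially if $\xi_u=0$, the class $c(w_u)$ dies over every factor of $L\otimes_{k_0}k$. Since $[L:k_0(u)]$ is odd, it dies over every factor of $k_0(u)\otimes_{k_0}k$. Apply Lemma 2.4 over $k$ to a function with divisor $u-l\cdot w$. The boundary terms vanish, so $l\cdot c(w)=0$. As $l$ is odd, $c(w)=0$.

Algebraic extensions of locally closed fields are locally closed, so Theorem 1.4 follows from Proposition 3.3. ∎
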